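\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\vp}{\varepsilon}
\newcommand{\bs}{\bar s}
\newcommand{\bt}{\bar t}
\newcommand{\ba}{\bar a}
\newcommand{\bd}{\bar d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\er}{\operatorname{er}}
\newcommand{\sld}{\operatorname{sl}}

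\begin{document}
\allowdisplaybreaks

\title[A uniformly convex space with no coarse Lipschitz copy of $\ell_p$]{A uniformly convex Banach space with no coarse Lipschitz copy of any $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a uniformly convex Banach space into which no $\ell_p$ embeds quasi-isometrically. This is a large scale version of the theorem of Figiel and Johnson. The convexified Tsirelson spaces do not have this property, since they absorb $\ell_p$ up to uniform homeomorphism. More generally, a Banach space that embeds quasi-isometrically into our space has no symmetric basic sequence and no $\ell_p$ spreading model. The proof rests on a concentration inequality for maps defined on evenly interlaced families of sets of rapidly increasing sizes. The obstruction it provides is detected neither by finite subsets of Hilbert space nor by the Hamming and Johnson graphs.
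\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:1}

For a long time the structure theory of Banach spaces was guided by the question whether every infinite dimensional space contains $c_0$ or some $\ell_p$. It was answered negatively in two steps. Tsirelson \cite{T} built a reflexive counterexample $T^*$, and Figiel and Johnson \cite{FJ} showed that a counterexample can be uniformly convex. The question also makes sense at large scales, where linear embeddings are replaced by coarse embeddings or by coarse Lipschitz embeddings. The latter are the quasi-isometric embeddings of geometric group theory (the definitions are in subsection \ref{SS:2.3}).

The first step has a large scale version. Baudier, Lancien and Schlumprecht \cite{BLS} proved that no $\ell_p$ coarsely embeds into $T^*$. Together with Motakis \cite{BLMS}, they then showed that the class of reflexive asymptotic-$c_0$ spaces is coarsely rigid, and that it is characterized by a concentration inequality on the Hamming graphs. All infinite dimensional spaces in this class have trivial cotype, so they are as far as possible from being uniformly convex.

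The second step meets two difficulties. By a theorem of Ostrovskii \cite{O}, $\ell_2$ coarsely embeds into every uniformly convex space with an unconditional basis. For such spaces one can therefore only hope to exclude coarse Lipschitz embeddings. But the standard uniformly convex spaces without $\ell_p$ do not exclude them. Using a method of Ribe \cite{R84}, Johnson, Lindenstrauss and Schechtman \cite{JLS} showed that the $p$-convexified Tsirelson space $T^{(p)}$, $1<p<\infty$, is uniformly homeomorphic to $T^{(p)}\oplus\ell_p$. Thus $\ell_p$ coarse Lipschitz embeds into $T^{(p)}$. One is led to ask whether every super-reflexive space of infinite dimension contains a coarse Lipschitz copy of some $\ell_p$.

The usual obstructions do not decide this question. Ribe's theorem \cite{R78} compares finite dimensional subspaces. The approximate midpoint principle, the inequality of Kalton and Randrianarivony \cite{KR}, and their refinements \cite{K,B} compare asymptotic moduli of convexity and smoothness (see \cite{GLZ,BL} for accounts of these methods). On the other hand, Krivine's theorem \cite{Kr} gives for each space an exponent $p$ such that the spaces $\ell_p^n$ occur both among its subspaces and in its asymptotic structure. For this exponent those comparisons are silent.

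We show that the answer is negative. To our knowledge, no super-reflexive example was known.

\begin{thmAlfa}\label{thmA}
For every $r>2$ there is an infinite dimensional, uniformly convex and uniformly smooth Banach space $X$ with a $1$-unconditional basis, of type $2$ and cotype $r$, into which no $\ell_p$, $1\le p<\infty$, coarse Lipschitz embeds.

More generally, a Banach space that coarse Lipschitz embeds into $X$ contains no symmetric basic sequence, and none of its basic sequences has a spreading model equivalent to the unit vector basis of some $\ell_p$.
\end{thmAlfa}

In particular, no Banach space uniformly homeomorphic to $X$ contains an $\ell_p$. Also, $X$ contains no coarse Lipschitz copy of an Orlicz or Lorentz sequence space, of an infinite dimensional asymptotic-$\ell_p$ space, or, by \cite{KM}, of an infinite dimensional stable space.

The space $X$ is $X_\theta$ with $\theta=1-2/r$, where $X_\theta$, $0<\theta<1$, is defined in Section \ref{S:3}. It is built from a norm of the kind introduced by Odell and Schlumprecht in \cite{OS}. We make that norm uniformly convex by the interpolation procedure that was applied to Schlumprecht's space \cite{S} in \cite{CKKM}. Theorem \ref{thmA} comes from the following rigidity result, which says that two different exponents are inherited under coarse Lipschitz embeddings.

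\begin{thmAlfa}\label{thmB}
Let $Z$ be a Banach space that coarse Lipschitz embeds into $X_\theta$, and let $(e_n)$ be a spreading model of a normalized weakly null sequence in $Z$.
\begin{enumerate}
\item[(i)] For every $q>2$ there is $c>0$ such that $\|e_1+\dots+e_k\|\ge ck^{1/q}$ for all $k$.
\item[(ii)] There is $C$ such that, for all $k$, the span of $(e_n)$ contains disjointly supported unit vectors $v_1,\dots,v_k$ with $\|v_1+\dots+v_k\|\le Ck^{1/2-\theta/4}$.
\end{enumerate}
\end{thmAlfa}

Part (i) is an application of a theorem of Kalton \cite{K}. The new part is (ii). It follows from a concentration inequality (Theorem \ref{T:4.2}) in which the Hamming graphs are replaced by sets of \emph{rulers}. A ruler consists of $k$ finite sets of rapidly increasing sizes, interlaced like the graduations of a measuring stick. It is the pattern of the yardstick vectors that Kutzarova and Lin \cite{KL} used to find the spaces $\ell_\infty^n$ in Schlumprecht's space. A ruler can be moved in two ways, by erasing one graduation or by sliding it. We show that a map into $X_\theta$ which varies little under both moves is concentrated on a large set of rulers.

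Here is the idea of the proof. A norming functional of $X_\theta$ is assembled from functionals of different weights. We split the functional that norms the image of a ruler into $k$ parts, according to which graduation is responsible for the first large weight that one meets in it. The $j$-th part almost vanishes on the image of the ruler with the $j$-th graduation erased. For a single functional this is of no use, because all $k$ parts may have norm close to one. After averaging over the slides of the ruler, however, the norms of the parts become square summable. The splitting and the averaging are linear statements and are proved in Section \ref{S:3}. The concentration inequality is proved in Section \ref{S:4}. In Section \ref{S:5} we deduce the two theorems, and we show that the compression exponent of $\ell_2$ in $X_\theta$ is smaller than one.

\section{Preliminaries}\label{S:2}

\subsection{Notation}\label{SS:2.1}
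All spaces are real. For an infinite set $\M\subset\N$ we write $[\M]^k$ for the set of its subsets with $k$ elements and $[\M]^\omega$ for the set of its infinite subsets. Finite sets are listed in increasing order, and $E<F$ means $\max E<\min F$. When they denote sets of coordinates or weights, intervals are intervals of integers. The space of finitely supported sequences is $c_{00}$, and $c_{00}^+$ is its positive cone. Products, powers and inequalities of sequences are taken coordinatewise, $\langle g,z\rangle=\sum_n g(n)z(n)$, and $Ez$ is the restriction of $z$ to $E\subset\N$. A set $\mathcal G\subset c_{00}^+$ is \emph{solid} if $0\le g'\le g\in\mathcal G$ implies $g'\in\mathcal G$.

\subsection{Rulers}\label{SS:2.2}
Let $\PP=\{2,4,8,\dots\}$. A \emph{ruler of order $k$} is a subset of $\PP$ of the form
\[
\bs=\{d_1<\dots<d_k<a_1<\dots<a_N\},\qquad\text{where } N=d_1+\dots+d_k.
\]
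We call $d_1,\dots,d_k$ its \emph{sizes} and $a_1,\dots,a_N$ its \emph{marks}. Note that $N<2d_k\le a_1$. For $\M\in[\PP]^\omega$, the set of rulers of order $k$ contained in $\M$ is denoted by $\cR_k(\M)$. A set cannot be a ruler of two different orders.

The $N$ fractions
\[
\frac{2l-1}{2d_j},\qquad 1\le j\le k,\quad 1\le l\le d_j,
\]
are in lowest terms, hence distinct. We match them with the marks in increasing order, and we call the fraction matched with a mark its \emph{position}. The \emph{$j$-th graduation} $A_j(\bs)$ is the set of the $d_j$ marks whose position has denominator $2d_j$. Put $D=d_1$. For $1\le b\le D$, the \emph{$b$-th period} of $\bs$ is the set of marks whose position lies between $(b-1)/D$ and $b/D$. Each period consists of $N/D$ consecutive marks, and the graduations are interlaced in the same way in all periods.

If $k\ge2$ and $1\le j\le k$, then
\[
\bs^{(j)}=\bs\setminus\big(\{d_j\}\cup A_j(\bs)\big)
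\]
is a ruler of order $k-1$ in which every remaining mark keeps its position. We say that it is obtained by \emph{erasing} the $j$-th graduation. Next, let $0<\delta<1$. A ruler $\bs'$ with the same sizes as $\bs$ is a \emph{$\delta$-slide} of $\bs$ if, for some integer $0\le\tau\le\delta D$, it is obtained by removing the first $\tau$ periods of $\bs$ and adding $\tau N/D$ marks larger than $a_N$. By periodicity, a mark common to $\bs$ and $\bs'$ belongs to the same graduation in both.

For a map $F$ from $\cR_k(\M)\cup\cR_{k-1}(\M)$ into a Banach space we put
\begin{align*}
\er(F)&=\sup\big\{\|F(\bs)-F(\bs^{(j)})\|:\bs\in\cR_k(\M),\ 1\le j\le k\big\},\\
\sld_\delta(F)&=\sup\big\{\|F(\bs)-F(\bs')\|:\bs,\bs'\in\cR_k(\M),\ \bs'\text{ is a $\delta$-slide of }\bs\big\}.
\end{align*}

\subsection{Embeddings and spreading models}\label{SS:2.3}
For a map $f:Z\to Y$ between Banach spaces, let $\omega_f(t)$ be the supremum of $\|f(z)-f(z')\|$ over $\|z-z'\|\le t$, and let $\rho_f(t)$ be its infimum over $\|z-z'\|\ge t$. The map is a \emph{coarse embedding} if $\omega_f$ is finite and $\rho_f(t)\to\infty$. It is a \emph{coarse Lipschitz embedding} if there are $L\ge1$ and $B\ge0$ such that
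\begin{equation}\label{E:CL}
L^{-1}\|z-z'\|-B\le\|f(z)-f(z')\|\le L\|z-z'\|+B\qquad\text{for all }z,z'\in Z.
\end{equation}
Replacing $f$ by $z\mapsto f(tz)/t$ with $t$ large, we may always take $B=1$. A uniform homeomorphism between Banach spaces is a coarse Lipschitz embedding.

A normalized weakly null sequence $(z_n)$ has a \emph{spreading model} $(e_n)$ if, for all $k$ and all scalars $\xi_1,\dots,\xi_k$, the norm of $\sum_i\xi_iz_{l_i}$ tends to $\|\sum_i\xi_ie_i\|$ as $l_1<\dots<l_k$ tend to infinity. Every normalized weakly null sequence has a subsequence with a spreading model. The norm of $\sum_i\xi_ie_{l_i}$ does not depend on $l_1<\dots<l_k$, and it does not increase when some terms are deleted. We refer to \cite{BeLa} for these facts.

We use two known results on coarse Lipschitz embeddings. Both are also presented in \cite[Section 3]{GLZ}. Recall that the modulus of asymptotic uniform convexity of $Y$ is
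\[
\bar\delta_Y(t)=\inf_{\|y\|=1}\ \sup_{\dim(Y/Y_0)<\infty}\ \inf_{y'\in Y_0,\ \|y'\|=1}\|y+ty'\|-1.
\]

\begin{thm}[Ribe \cite{R78}]\label{T:Ribe}
If $Z$ coarse Lipschitz embeds into $Y$, then the finite dimensional subspaces of $Z$ embed linearly into $Y$ with uniformly bounded distortion. In particular, super-reflexivity and cotype pass from $Y$ to $Z$.
\end{thm}

\begin{thm}[Kalton \cite{K}]\label{T:Kalton}
Let $1\le q<\infty$, and suppose that $\bar\delta_Y(t)\ge(1+t^q)^{1/q}-1$ for all $t>0$. If $Z$ coarse Lipschitz embeds into $Y$, then there is $c>0$ such that every spreading model $(e_n)$ of a normalized weakly null sequence in $Z$ satisfies $\|e_1+\dots+e_k\|\ge ck^{1/q}$ for all $k$.
\end{thm}

\section{The spaces $X_\theta$ and their norming functionals}\label{S:3}

For $i\ge1$ put $m_i=2^{i+4}$ and $n_i=2^{m_i}$. Then
\begin{equation}\label{E:param}
m_{i+1}=2m_i,\qquad n_{i+1}=n_i^2,\qquad \kappa:=\Big(\sum_{i=1}^\infty m_i^{-2}\Big)^{1/2}<\frac1{20}.
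\end{equation}
Following Odell and Schlumprecht \cite{OS}, we consider a norm on $c_{00}$ that satisfies
\begin{equation}\label{E:V}
\|z\|_V=\max\Big\{\|z\|_\infty,\Big(\sum_{i=1}^\infty\|z\|_{(i)}^2\Big)^{1/2}\Big\},
\end{equation}
where
\[
\|z\|_{(i)}=\frac1{m_i}\sup\Big\{\sum_{l=1}^n\|E_lz\|_V: n\le n_i,\ E_1<\dots<E_n\Big\}.
\]
It is obtained by iterating the right-hand side of \eqref{E:V}, starting from $\|\cdot\|_\infty$. The iterates increase, and they are bounded by $\|\cdot\|_1$ because $\kappa\le1$. All these norms are invariant under changes of signs and under spreading of the coordinates. We refer to the indices $i$ as \emph{weights}.

Let $\cK$ be the set of $g\in c_{00}^+$ such that $\langle g,z\rangle\le\|z\|_V$ for all $z\in c_{00}$. For a set of weights $\Omega\subset\N$, let $\cK_\Omega$ be the set of $g\in c_{00}^+$ such that
\[
\langle g,z\rangle\le\Big(\sum_{i\in\Omega}\|z\|_{(i)}^2\Big)^{1/2}\qquad\text{for all }z\in c_{00}.
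\]
These sets are convex and solid, $\cK_\Omega$ increases with $\Omega$, and $\cK_\Omega\subset\cK$. The coordinates of an element of $\cK$ are at most $1$, and those of an element of $\cK_\Omega$ are at most $(\sum_{i\in\Omega}m_i^{-2})^{1/2}$. Every $u\in c_{00}^+$ with $\|u\|_1\le1$ belongs to $\cK$.

\begin{lem}\label{L:dual}
\begin{enumerate}
\item[(a)] If $\Omega_1,\dots,\Omega_n$ are disjoint and $g_l\in\cK_{\Omega_l}$ for each $l$, then $g_1+\dots+g_n\in\sqrt n\,\cK$.
\item[(b)] $\cK_{\Omega\cup\Omega'}\subset\cK_\Omega+\cK_{\Omega'}$.
\item[(c)] Every $g\in\cK$ can be written as $g=u+\sum_{i=1}^\infty\alpha_ih_i$, with $u\ge0$, $\|u\|_1\le1$, $\alpha_i\ge0$, $\sum_i\alpha_i^2\le1$ and $h_i\in\cK_{\{i\}}$, where $u$ and all the $h_i$ are supported in $\supp g$.
\item[(d)] $\cK_{\{i\}}$ is the convex hull of the sequences $m_i^{-1}(g_1+\dots+g_n)$, where $n\le n_i$ and $g_1,\dots,g_n\in\cK$ have successive supports.
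\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the Cauchy--Schwarz inequality. For (b) and (c) we work in $\R^E$, where $E$ is the support of the given functional $g$. By the Hahn--Banach theorem, a functional dominated by a sum of two seminorms is a sum of two functionals dominated by these seminorms. In the same way, a functional dominated by $(\sum_i\|\cdot\|_{(i)}^2)^{1/2}$ has the form $\sum_i\alpha_ih_i$, with $\sum_i\alpha_i^2\le1$ and $h_i$ dominated by $\|\cdot\|_{(i)}$. This gives the decompositions with terms of arbitrary sign. We replace all terms by their absolute values, and then multiply them by a common sequence with values in $[0,1]$ so that their sum is $g$ again.

In (d), the listed sequences clearly belong to $\cK_{\{i\}}$. Let $h\in\cK_{\{i\}}$, and let $\mathcal G$ be the set of listed sequences supported in $E=\supp h$. It is compact and solid, so for $z\in\R^E$ we have
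\[
\langle h,z\rangle\le\langle h,z^+\rangle\le\|z^+\|_{(i)}=\max_{g\in\mathcal G}\langle g,z^+\rangle=\max_{g\in\mathcal G}\langle g,z\rangle .
\]
Hence $h$ lies in the convex hull of $\mathcal G$.
\end{proof}

\begin{defin}
Let $0<\theta<1$. For $g\in c_{00}^+$ and a sequence $x$ put
\[
[x]_g=\Big(\sum_n g(n)^\theta x(n)^2\Big)^{1/2}.
\]
The space $X_\theta$ is the completion of $c_{00}$ under the norm $\|x\|=\sup_{g\in\cK}[x]_g$.
\end{defin}

We fix $\theta$ for the rest of the paper and put $r=2/(1-\theta)$. The unit vectors form a normalized $1$-unconditional and $1$-spreading basis of $X_\theta$. For fixed $g$, the function $[\,\cdot\,]_g$ is a seminorm. For fixed $x$, the function $g\mapsto[x]_g^2$ is increasing, concave, subadditive and homogeneous of degree $\theta$. We use these facts freely.

\begin{prop}\label{P:space}
The space $X_\theta$ is uniformly convex and uniformly smooth, of type $2$ and cotype $r$. For every $q>2$ there is $C_q$ such that
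\begin{equation}\label{E:block}
C_q^{-1}\Big(\sum_l\|x_l\|^q\Big)^{1/q}\le\Big\|\sum_lx_l\Big\|\le\Big(\sum_l\|x_l\|^2\Big)^{1/2}
\end{equation}
for all finite block sequences $(x_l)$, and $X_\theta$ has an equivalent norm with $\bar\delta(t)\ge(1+t^q)^{1/q}-1$ for all $t>0$.
\end{prop}

\begin{proof}
It is immediate that $X_\theta$ is $2$-convex with constant one, which also gives the upper estimate in \eqref{E:block}. Let $x_l\in c_{00}$, $g_l\in\cK$, and $\pi_l\ge0$ with $\sum_l\pi_l=1$. By H\"older's inequality,
\[
\sum_l(\pi_lg_l)^\theta x_l^2\le\Big(\sum_l\pi_lg_l\Big)^\theta\Big(\sum_l|x_l|^r\Big)^{2/r}
\]
coordinatewise. Since $\cK$ is convex, $\sum_l\pi_l^\theta\|x_l\|^2\le\|(\sum_l|x_l|^r)^{1/r}\|^2$. Optimizing over $(\pi_l)$, we see that $X_\theta$ is $r$-concave with constant one. A lattice that is $2$-convex and $r$-concave with constants one is uniformly convex and uniformly smooth, of type $2$ and cotype $r$ \cite[Section 1.f]{LT}.

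Let $x_1,\dots,x_n$ be a block sequence, and let $i$ be minimal with $n\le n_i$. Then $m_i\le32\log_2(2n)$, and Lemma \ref{L:dual}(d) gives $\sum_l\|x_l\|^2\le m_i^\theta\|\sum_lx_l\|^2$. Hence, in any finite block sequence whose sum has norm one, the $n$-th largest term has norm at most $(32\log_2(2n)/n)^{1/2}$. This proves the lower estimate in \eqref{E:block}. It follows that
\[
\|x\|'=\sup\Big\{\Big(\sum_l\|E_lx\|^q\Big)^{1/q}:E_1<E_2<\cdots\Big\}
\]
is an equivalent norm. It satisfies $(\|x+y\|')^q\ge(\|x\|')^q+(\|y\|')^q$ whenever $\supp x<\supp y$, which gives the last assertion.
\end{proof}

The next set function measures at the same time how much of a vector is located in $\Omega$ and how much of it is normed by weights in $\Omega$. For $y\in X_\theta$ and $\Omega\subset\N$ put
\[
\sigma_y(\Omega)=\|\Omega y\|^2+\sup_{g\in\cK_\Omega}[y]_g^2.
\]

\begin{lem}\label{L:sigma}
The function $\sigma_y$ is increasing and countably subadditive. If $\Omega_1,\dots,\Omega_n$ are disjoint, then
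\begin{equation}\label{E:exh}
\sum_{l=1}^n\sigma_y(\Omega_l)\le\big(n^\theta+n^{1-\theta/2}\big)\|y\|^2.
\end{equation}
\end{lem}

\begin{proof}
Monotonicity is clear, and finite subadditivity follows from $2$-convexity and Lemma \ref{L:dual}(b). The coordinates of the elements of $\cK_{(w,\infty)}$ tend to zero uniformly as $w\to\infty$. Approximating $y$ by a vector in $c_{00}$, we deduce that $\sigma_y((w,\infty))\to0$. This gives countable subadditivity.

By $r$-concavity and H\"older's inequality, $\sum_l\|\Omega_ly\|^2\le n^\theta\|y\|^2$. If $g_l\in\cK_{\Omega_l}$, then $g=\frac1n\sum_lg_l$ belongs to $n^{-1/2}\cK$ by Lemma \ref{L:dual}(a). By concavity, $\sum_l[y]_{g_l}^2\le n[y]_g^2\le n^{1-\theta/2}\|y\|^2$.
\end{proof}

We now come to the two lemmas on which the paper rests. The following definition is designed to record the norm that a functional will have after it has been averaged over slides.

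\begin{defin}
Fix $\Lambda\in\N$. A \emph{frame} is a sequence $P=(P_1<\dots<P_D)$ of non-empty finite subsets of $\N$, where $D$ is a multiple of $n_\Lambda$. For $1\le i\le\Lambda$ and $1\le l\le n_i$, the set
\[
C_{i,l}=\bigcup\big\{P_b:(l-1)D/n_i<b\le lD/n_i\big\}
\]
is a \emph{cell of level $i$}. An \emph{array} is a family $\lambda=(\lambda_{i,l})$ of non-negative numbers with the same indices. Its \emph{cost} is
\[
c(\lambda)=\Big(\sum_{i=1}^\Lambda c_i(\lambda)^2\Big)^{1/2},\qquad\text{where }c_i(\lambda)=\frac{m_i}{n_i}\sum_{l=1}^{n_i}\lambda_{i,l}.
\]
We denote by $\cK(P,\lambda)$ the set of all sums $\sum_{i,l}\lambda_{i,l}h_{i,l}$, where $h_{i,l}\in\cK$ is supported in $C_{i,l}$.
\end{defin}

Since $\cK$ is convex and solid, $\cK(P,\lambda)$ increases with $\lambda$, and $\cK(P,\lambda)+\cK(P,\mu)\subset\cK(P,\lambda+\mu)$. The cost is subadditive.

\begin{lem}[Averaging]\label{L:avg}
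Let $D$ be a multiple of $n_\Lambda$, let $1\le J\le D$, and let $P_1<\dots<P_{D+J-1}$ be non-empty finite sets. For $0\le\tau<J$ put $P^\tau=(P_{\tau+1},\dots,P_{\tau+D})$. If $\lambda$ is an array and $g_\tau\in\cK(P^\tau,\lambda)$ for each $\tau$, then
\[
\frac1J\sum_{\tau=0}^{J-1}g_\tau\in\frac DJ\,c(\lambda)\,\cK .
\]
\end{lem}

\begin{proof}
Let $z\in c_{00}$, and let $C^\tau_{i,l}$ be the cells of $P^\tau$. Fix $i$ and $l$. A residue class modulo $D/n_i$ contains at most $n_i$ of the numbers $\tau$, and the corresponding cells $C_{i,l}^\tau$ are successive. Summing over the residue classes, we get $\sum_\tau\|C^\tau_{i,l}z\|_V\le(D/n_i)m_i\|z\|_{(i)}$. Therefore
\[
\sum_\tau\langle g_\tau,z\rangle\le\sum_{i,l}\lambda_{i,l}\sum_\tau\|C^\tau_{i,l}z\|_V\le D\sum_ic_i(\lambda)\|z\|_{(i)}\le D\,c(\lambda)\|z\|_V.\qedhere
\]
\end{proof}

\begin{lem}[Splitting]\label{L:split}
Let $0=w_0<w_1<\dots<w_H$ be integers. Put $\Lambda=w_H+1$ and $M_t=2n_{w_{t-1}+1}$ for $1\le t\le H$. Let $P$ be a frame, and let $\Omega_0,\dots,\Omega_k$ be a partition of $\N$. Then every $g\in\cK$ supported in $\bigcup_bP_b$ can be written as
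\[
g=g^*+\sum_{j=0}^kg^j,\qquad g^j=\sum_{t=1}^Hg^{j,t},
\]
in such a way that, for some arrays $\lambda^0,\dots,\lambda^k,\lambda^*$,
\begin{enumerate}
\item[(a)] $g^{j,t}\in M_t\,\cK_{\Omega_j\cap(w_t,\infty)}$ for all $j$ and $t$;
\item[(b)] $g^j\in\cK(P,\lambda^j)$ for all $j$, and $\big(\sum_jc(\lambda^j)^2\big)^{1/2}\le64$;
\item[(c)] $g^*\in\cK(P,\lambda^*)$ and $c(\lambda^*)\le32\cdot2^{-H}$.
\end{enumerate}
\end{lem}

\begin{proof}
The proof consists of $H$ applications of the following claim.

\smallskip
\noindent\emph{Claim. Let $1\le t\le H$. Let $\mu$ be an array with $c(\mu)\le32$ that vanishes above level $w_{t-1}+1$, and let $h\in\cK(P,\mu)$. Then $h=h'+\sum_{j=0}^kg^{j,t}$, where the $g^{j,t}$ satisfy {\rm(a)}, $g^{j,t}\in\cK(P,\lambda^{j,t})$ and $h'\in\cK(P,\mu')$. Here $\mu'$ vanishes above level $w_t+1$, and}
\[
\sum_{j=0}^kc(\lambda^{j,t})^2\le c(\mu)^2,\qquad c(\mu')\le\tfrac12c(\mu).
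\]

Assume the claim for a moment. We have $g=\sum_lC_{1,l}\,g\in\cK(P,\mu)$, where $\mu$ equals $1$ on level one and $0$ elsewhere, and $c(\mu)=m_1=32$. We apply the claim to $g$ with $t=1$, then to the remainder $h'$ with $t=2$, and so on. Let $g^*$ be the last remainder, let $\lambda^*$ be its array, and put $\lambda^j=\sum_t\lambda^{j,t}$. Then (a) and (c) hold. By Minkowski's inequality, $(\sum_jc(\lambda^j)^2)^{1/2}\le32\sum_t2^{1-t}\le64$, which is (b).

To prove the claim, write $h=\sum_{i,l}\mu_{i,l}h_{i,l}$, with $h_{i,l}\in\cK$ supported in $C_{i,l}$. Only levels $i\le w_{t-1}+1\le w_t$ occur. Lemma \ref{L:dual}(c) gives
\[
h_{i,l}=u^{i,l}+\sum_{\nu=1}^\infty\alpha_\nu^{i,l}h_\nu^{i,l},\qquad h_\nu^{i,l}\in\cK_{\{\nu\}},
\]
with all terms supported in $C_{i,l}$.

\smallskip
\noindent\emph{Large weights.} Let $\Omega_j'=\Omega_j\cap(w_t,\infty)$, and put
\[
g^{j,t}=\sum_{i,l}\mu_{i,l}\sum_{\nu\in\Omega'_j}\alpha_\nu^{i,l}h_\nu^{i,l},\qquad
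\beta_j^{i,l}=\Big(\sum_{\nu\in\Omega_j'}(\alpha_\nu^{i,l})^2\Big)^{1/2},\qquad
\lambda^{j,t}_{i,l}=\mu_{i,l}\beta_j^{i,l}.
\]
The inner sum in $g^{j,t}$ belongs to $\beta_j^{i,l}\cK_{\Omega_j'}$, so $g^{j,t}\in\cK(P,\lambda^{j,t})$. Property (a) follows from the convexity of $\cK_{\Omega_j'}$ and the estimate
\[
\sum_{i,l}\mu_{i,l}=\sum_i\frac{n_i}{m_i}c_i(\mu)\le n_{w_{t-1}+1}\,\kappa\,c(\mu)\le M_t.
\]
Since $\sum_j(\beta_j^{i,l})^2\le1$, Minkowski's inequality gives $\sum_jc_i(\lambda^{j,t})^2\le c_i(\mu)^2$ for each $i$. Hence $\sum_jc(\lambda^{j,t})^2\le c(\mu)^2$.

\smallskip
\noindent\emph{The remainder.} It is equal to
\[
h'=\sum_{i,l}\mu_{i,l}\Big(u^{i,l}+\sum_{\nu\le w_t}\alpha_\nu^{i,l}h_\nu^{i,l}\Big).
\]
We represent each of its terms at a finer level. First cut $u^{i,l}$ along the cells of level $i+1$ and normalize the pieces in $\ell_1$. This shows that $u^{i,l}\in\cK(P,\lambda)$ for an array $\lambda$ that is concentrated on level $i+1$ and whose entries add up to at most $1$. Thus
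\begin{equation}\label{E:leaf}
c_{i+1}(\lambda)\le\frac{m_{i+1}}{n_{i+1}}=\frac{m_i}{n_i}\cdot\frac2{n_i}.
\end{equation}
Next let $\nu\le w_t$, and put $s=\max(i,\nu)+1\le w_t+1$. The cell $C_{i,l}$ is the union of $n_s/n_i$ successive cells of level $s$, and $n_\nu\le n_s/n_i$ by \eqref{E:param}. If at most $n_\nu$ elements of $\cK$ with successive supports in $C_{i,l}$ are cut along these cells, the number of non-zero pieces is at most $n_\nu+n_s/n_i\le2n_s/n_i$, and each piece belongs to $\cK$. By Lemma \ref{L:dual}(d), it follows that $h_\nu^{i,l}\in\cK(P,\lambda)$ for an array $\lambda$ that is concentrated on level $s$ and whose entries add up to at most $2n_s/(n_im_\nu)$. Thus
\begin{equation}\label{E:small}
c_s(\lambda)\le\frac{2m_s}{n_im_\nu}=\frac{m_i}{n_i}\cdot\frac4{m_{\min(i,\nu)}}.
\end{equation}

Let $\mu'$ be the sum of all these arrays, each multiplied by the coefficient of the corresponding term of $h'$. Then $h'\in\cK(P,\mu')$, and $\mu'$ vanishes on level one and above level $w_t+1$. Put
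\[
\bar\alpha_{i,\nu}=\frac{m_i}{n_i}\sum_l\mu_{i,l}\alpha_\nu^{i,l},\qquad\text{so that}\qquad\Big(\sum_\nu\bar\alpha_{i,\nu}^2\Big)^{1/2}\le c_i(\mu).
\]
By \eqref{E:leaf} and \eqref{E:small}, for $1\le i\le w_t$,
\[
c_{i+1}(\mu')\le\frac2{n_i}c_i(\mu)+\sum_{\nu\le i}\frac4{m_\nu}\bar\alpha_{i,\nu}+\sum_{i'<i}\frac4{m_{i'}}\bar\alpha_{i',i}.
\]
The second term is at most $4\kappa c_i(\mu)$. The third term, as a sequence indexed by $i$, has $\ell_2$-norm at most $\sum_{i'}4c_{i'}(\mu)/m_{i'}\le4\kappa c(\mu)$. We conclude that $c(\mu')\le(2/n_1+8\kappa)c(\mu)\le c(\mu)/2$.
\end{proof}

\section{A concentration inequality for rulers}\label{S:4}

The first lemma attaches an interval of integers to each element of a suitable infinite set. Up to a small error, and apart from an initial segment, the image of a ruler is located in the intervals attached to its own elements, and it is normed only by weights in these intervals. The statement about location is a variant of the weak limit decomposition in \cite[Lemma 4.1]{BLMS}. It will be important that the function $\eta$ below does not depend on $\vp$.

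\begin{lem}\label{L:loc}
Let $k\ge2$ and $\M\in[\PP]^\omega$, and let $F$ be a map from $\cR_k(\M)\cup\cR_{k-1}(\M)$ into the unit ball of $X_\theta$. There is a function $\eta:\N\to[0,\infty)$ tending to zero with the following property. For every $\vp>0$ there are $\LL\in[\M]^\omega$ and a partition of $\N$ into non-empty finite intervals $(I_a)_{a\in\LL}$, with $I_a<I_{a'}$ for $a<a'$, such that
\[
\sigma_{F(\bs)}\big((w,\infty)\setminus I(\bs)\big)\le\eta(w)+\vp
\]
for all $w\in\N$ and $\bs\in\cR_k(\LL)\cup\cR_{k-1}(\LL)$. Here $I(A)=\bigcup_{a\in A}I_a$ for $A\subset\LL$.
\end{lem}

\begin{proof}
For $\ell\in\{k-1,k\}$ let $\cT_\ell$ be the tree of initial segments of elements of $\cR_\ell(\M)$. It has no infinite branch, and its maximal elements are the rulers. If $\bt\in\cT_\ell$ is not maximal, then $\bt\cup\{a\}\in\cT_\ell$ for every $a\in\M$ beyond $\bt$. Fix a free ultrafilter $\mathcal U$ on $\M$. We define functions $\sigma^\ell_{\bt}$ on the finite subsets of $\N$ by recursion from the maximal elements: $\sigma^\ell_{\bs}=\sigma_{F(\bs)}$ if $\bs\in\cR_\ell(\M)$, and
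\[
\sigma^\ell_{\bt}(\Omega)=\lim_{a,\,\mathcal U}\sigma^\ell_{\bt\cup\{a\}}(\Omega)
\]
if $\bt$ is not maximal. Inequality \eqref{E:exh}, with $\|y\|$ replaced by $1$, passes to these limits. Its right-hand side is $o(n)$, and therefore
\[
\eta^\ell_{\bt}(w):=\sup\big\{\sigma^\ell_{\bt}(\Omega):\Omega\subset(w,\infty)\text{ finite}\big\}
\]
decreases to zero as $w\to\infty$. We put $\eta=\max(\eta^{k-1}_\emptyset,\eta^k_\emptyset)$.

Given $\vp$, let $\vp_v=4^{-v}\vp$ and $W_0=0$. We choose $a_1<a_2<\cdots$ in $\M$ and integers $W_0<W_1<W_2<\cdots$ in turn. At stage $v$ we first take $a_v$ such that
\begin{equation}\label{E:loc1}
\sigma^\ell_{\bt\cup\{a_v\}}(\Omega)\le\sigma^\ell_{\bt}(\Omega)+\vp_v
\end{equation}
for both values of $\ell$, all $\Omega\subset[1,W_{v-1}]$, and all non-maximal $\bt\in\cT_\ell$ contained in $\{a_1,\dots,a_{v-1}\}$. We then take $W_v$ such that
\begin{equation}\label{E:loc2}
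\eta^\ell_{\bt}(W_v)\le\vp_v
\end{equation}
for both values of $\ell$ and all $\bt\in\cT_\ell$ contained in $\{a_1,\dots,a_v\}$. Each choice involves finitely many conditions. Put $\LL=\{a_1,a_2,\dots\}$ and $I_{a_v}=(W_{v-1},W_v]$.

Let $\bs\in\cR_\ell(\LL)$ and $a_v\notin\bs$. Put $\Omega=I_{a_v}\cap(w,\infty)$ and $\bt=\bs\cap\{a_1,\dots,a_{v-1}\}$. The elements of $\bs\setminus\bt$ have indices larger than $v$. Adding them one at a time and using \eqref{E:loc1}, we get
\[
\sigma_{F(\bs)}(\Omega)\le\sigma^\ell_{\bt}(\Omega)+\sum_{v'>v}\vp_{v'}\le\sigma^\ell_{\bt}(\Omega)+\vp_v.
\]
Now $\sigma^\ell_{\bt}(\Omega)\le\eta(w)$ if $v=1$, and $\sigma^\ell_{\bt}(\Omega)\le\vp_{v-1}$ by \eqref{E:loc2} if $v>1$. It remains to sum over $v$, using Lemma \ref{L:sigma}.
\end{proof}

\begin{thm}\label{T:4.2}
Let $k\ge2$, $\delta\in\{\frac12,\frac14,\frac18,\dots\}$, $\M\in[\PP]^\omega$ and $\vp>0$. For every bounded map $F:\cR_k(\M)\cup\cR_{k-1}(\M)\to X_\theta$ there are $\bd=\{d_1,\dots,d_k\}\in[\M]^k$ and $\LL\in[\M]^\omega$, with $d_k<\min\LL$, such that
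\[
\diam\big\{F(\bd\cup\ba):\ba\in[\LL]^{d_1+\dots+d_k}\big\}\le2\sld_\delta(F)+18\,\delta^{-\theta/2}k^{1/2-\theta/4}\er(F)+\vp.
\]
\end{thm}

\begin{proof}
By homogeneity we may assume that $F$ takes its values in the unit ball. Put $\gamma=\vp/13$.

\smallskip
\noindent\emph{Step 1: choice of the parameters.} Let $\eta$ be given by Lemma \ref{L:loc}. Choose $H$ such that
\begin{equation}\label{E:H}
\big(33\cdot2^{-H}/\delta\big)^{\theta/2}\le\gamma.
\end{equation}
The number $M_t$ of Lemma \ref{L:split} depends only on $w_{t-1}$. We can therefore choose $0=w_0<w_1<\dots<w_H$ recursively so that $M_t\eta(w_t)\le\gamma^2/(2kH)$ for $1\le t\le H$. Put $\Lambda=w_H+1$. Lemma \ref{L:loc}, applied with $\vp'=\gamma^2/(2kHM_H)$, provides a set $\LL_0$ and intervals $(I_a)_{a\in\LL_0}$. For every $\bs\in\cR_k(\LL_0)\cup\cR_{k-1}(\LL_0)$ we then have
\begin{equation}\label{E:null}
[F(\bs)]_g\le\frac\gamma{\sqrt k}\qquad\text{whenever}\quad g\in\sum_{t=1}^HM_t\,\cK_{(w_t,\infty)\setminus I(\bs)},
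\end{equation}
because $[F(\bs)]_g^2\le\sum_tM_t^\theta(\eta(w_t)+\vp')\le\gamma^2/k$.

Choose $\bd\in[\LL_0]^k$ so far out that $D=d_1$ is at least $\max(n_\Lambda,1/\delta)$ and that $W=\max I_{d_k}$ satisfies $\eta(W)\le\gamma^2/2$. Since $D$, $n_\Lambda$ and $1/\delta$ are powers of two, $n_\Lambda$ divides $D$ and $J=\delta D$ is an integer. Put $N=d_1+\dots+d_k$.

\smallskip
\noindent\emph{Step 2: splitting the norming functionals.} Let $\bs=\bd\cup\ba$, where $\ba$ consists of $N$ elements of $\LL_0$ larger than $d_k$. Let $y_{\bs}$ be the restriction of $F(\bs)$ to $(W,\infty)$. By Lemma \ref{L:loc},
\[
\|y_{\bs}-I(\ba)y_{\bs}\|^2\le\eta(W)+\vp'\le\gamma^2.
\]
Hence there is $g_{\bs}\in\cK$, supported in the finite set $I(\ba)$, with $\|y_{\bs}\|\le[y_{\bs}]_{g_{\bs}}+\gamma$. Let $P(\bs)$ be the frame whose $b$-th term is the union of the intervals $I_a$ over the marks $a$ in the $b$-th period of $\bs$. We apply Lemma \ref{L:split} to $g_{\bs}$, to this frame, and to the partition
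\[
\Omega_0=\N\setminus I(\bs),\qquad\Omega_j=I\big(\{d_j\}\cup A_j(\bs)\big)\quad(1\le j\le k).
\]
This gives $g_{\bs}=g^*_{\bs}+\sum_{j=0}^kg^j_{\bs}$. By Lemma \ref{L:split}(a) and \eqref{E:null}, $[y_{\bs}]_{g^0_{\bs}}\le\gamma$. Therefore $\tilde g_{\bs}=g_{\bs}-g^0_{\bs}$, which belongs to $\cK$, satisfies
\begin{equation}\label{E:norming}
\|y_{\bs}\|\le[y_{\bs}]_{\tilde g_{\bs}}+2\gamma.
\end{equation}

\smallskip
\noindent\emph{Step 3: stabilization.} The arrays given by Lemma \ref{L:split} lie in a bounded subset of a fixed finite dimensional space, and so do the vectors $F(\bs)-y_{\bs}$. We round the entries of the arrays up to multiples of a small positive number and apply Ramsey's theorem to the sets $\ba$. We obtain an infinite set $\LL\subset\LL_0\cap(d_k,\infty)$ and arrays $\lambda^1,\dots,\lambda^k,\lambda^*$ with
\begin{equation}\label{E:costs}
\Big(\sum_{j=1}^kc(\lambda^j)^2\Big)^{1/2}\le65,\qquad c(\lambda^*)\le33\cdot2^{-H},
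\end{equation}
such that the following holds for all rulers $\bs,\bs'$ with sizes $\bd$ and marks in $\LL$:
\begin{gather}
g^j_{\bs}\in\cK(P(\bs),\lambda^j)\qquad\text{for }j\in\{1,\dots,k,*\},\label{E:same}\\
\big|\|y_{\bs}\|-\|y_{\bs'}\|\big|\le\gamma,\qquad\big\|(F(\bs)-y_{\bs})-(F(\bs')-y_{\bs'})\big\|\le\gamma.\label{E:stab}
\end{gather}

\smallskip
\noindent\emph{Step 4: sliding.} Write $\LL=\{a_1<a_2<\cdots\}$. For $0\le\tau<J$ put
\[
\bs_\tau=\bd\cup\big\{a_v:\tau N/D<v\le\tau N/D+N\big\},
\]
and let $y=y_{\bs_0}$. Each $\bs_\tau$ is a $\delta$-slide of $\bs_0$. By \eqref{E:stab} and \eqref{E:norming},
\[
\|y\|\le[y_{\bs_\tau}]_{\tilde g_{\bs_\tau}}+3\gamma\le[y]_{\tilde g_{\bs_\tau}}+\sld_\delta(F)+3\gamma.
\]
For $j\in\{1,\dots,k,*\}$ let $G^j=\frac1J\sum_\tau g^j_{\bs_\tau}$. The average of the functionals $\tilde g_{\bs_\tau}$ is $G^*+\sum_{j=1}^kG^j$. We average the last inequality over $\tau$. Since $g\mapsto[y]_g$ is concave and its square is subadditive, we get
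\begin{equation}\label{E:avg}
\|y\|\le[y]_{G^*}+\Big(\sum_{j=1}^k[y]_{G^j}^2\Big)^{1/2}+\sld_\delta(F)+3\gamma.
\end{equation}
The frames $P(\bs_\tau)$ are the consecutive windows of a single sequence of sets. Hence \eqref{E:same} and Lemma \ref{L:avg} give
\begin{equation}\label{E:G}
G^j\in\delta^{-1}c(\lambda^j)\,\cK\qquad\text{for }j\in\{1,\dots,k,*\}.
\end{equation}
In particular $[y]_{G^*}\le\gamma$, by \eqref{E:H} and \eqref{E:costs}.

\smallskip
\noindent\emph{Step 5: erasing.} Let $1\le j\le k$. A mark common to $\bs_0$ and $\bs_\tau$ belongs to the same graduation in both rulers. So for every $\tau$ the set $\{d_j\}\cup A_j(\bs_\tau)$ is disjoint from $\bs_0^{(j)}$. By Lemma \ref{L:split}(a) and convexity,
\[
G^j\in\sum_{t=1}^HM_t\,\cK_{(w_t,\infty)\setminus I(\bs_0^{(j)})}.
\]
We apply \eqref{E:null} to the ruler $\bs_0^{(j)}$ and use \eqref{E:G}. This yields
\[
[y]_{G^j}\le[F(\bs_0)]_{G^j}\le\big[F(\bs_0^{(j)})\big]_{G^j}+\big[F(\bs_0)-F(\bs_0^{(j)})\big]_{G^j}\le\frac\gamma{\sqrt k}+\Big(\frac{c(\lambda^j)}\delta\Big)^{\theta/2}\er(F).
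\]
By H\"older's inequality and \eqref{E:costs}, $\sum_{j=1}^kc(\lambda^j)^\theta\le65\,k^{1-\theta/2}$. Inserting these estimates into \eqref{E:avg}, we obtain
\[
\|y\|\le\sld_\delta(F)+9\,\delta^{-\theta/2}k^{1/2-\theta/4}\er(F)+5\gamma.
\]
By \eqref{E:stab}, the diameter in the statement is at most $2\|y\|+3\gamma$. This completes the proof.
\end{proof}

\section{Proof of Theorems A and B}\label{S:5}

Let $(e_n)$ be a spreading model of a normalized weakly null sequence, and put $\varphi(d)=\|e_1+\dots+e_d\|$. To a ruler $\bs$ with sizes $\bd=\{d_1,\dots,d_k\}$ we associate the vector
\[
v(\bs)=\sum_{j=1}^k\frac1{\varphi(d_j)}\sum_{a\in A_j(\bs)}e_a.
\]
It is a sum of $k$ disjointly supported unit vectors. Its norm depends only on $\bd$, and we denote it by $\psi(\bd)$. Note that $1\le\psi(\bd)\le k$. We prove Theorem \ref{thmB} in the following more precise form.

\begin{thm}[Theorem \ref{thmB}]\label{T:5.1}
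Let $Z$ be a Banach space that coarse Lipschitz embeds into $X_\theta$, and let $(e_n)$ be a spreading model of a normalized weakly null sequence $(z_n)$ in $Z$.
\begin{enumerate}
\item[(i)] For every $q>2$ we have $\inf_kk^{-1/q}\varphi(k)>0$.
\item[(ii)] There is $C$ such that, for all $k\in\N$ and $\M\in[\PP]^\omega$, some $\bd\in[\M]^k$ satisfies $\psi(\bd)\le Ck^{1/2-\theta/4}$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Proposition \ref{P:space} and Theorem \ref{T:Kalton}.

For (ii), let $f:Z\to X_\theta$ satisfy \eqref{E:CL} with $B=1$. By Theorem \ref{T:Ribe} the space $Z$ has cotype $r$, and so does the span of $(e_n)$. Since $(e_n)$ is unconditional, there is a constant $K$ such that
\begin{equation}\label{E:lower}
\Big(\sum_l\|x_l\|^r\Big)^{1/r}\le K\Big\|\sum_lx_l\Big\|
\end{equation}
for disjointly supported vectors $x_l$ in this span. Fix a power $\delta<1$ of $\frac12$ such that $16LK\delta^{1/r}\le1/(4L)$. After passing to a subsequence of $(z_n)$, we may assume that the linear map $S$ defined by $Se_n=z_n$ satisfies
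\begin{equation}\label{E:Schreier}
\tfrac12\|x\|\le\|Sx\|\le2\|x\|\qquad\text{whenever }|\supp x|\le2\min\supp x.
\end{equation}
The number of marks of a ruler is smaller than its first mark. So \eqref{E:Schreier} applies to $v(\bs)$, to $v(\bs)-v(\bs^{(j)})$, and to $v(\bs)-v(\bs')$ if $\bs$ and $\bs'$ have the same sizes.

The case $k=1$ is trivial, so let $k\ge2$. By Ramsey's theorem we may shrink $\M$ and find $\Psi\ge1$ such that $\Psi\le\psi(\bd)\le2\Psi$ for all $\bd\in[\M]^k$. Put $F(\bs)=f(Sv(\bs))$ for $\bs\in\cR_k(\M)\cup\cR_{k-1}(\M)$. This map is bounded. Since $v(\bs)-v(\bs^{(j)})$ is a unit vector, $\er(F)\le2L+1\le3L$.

Let $\bs'$ be a $\delta$-slide of $\bs$ by $\tau$ periods. Then $v(\bs)-v(\bs')=x-x'$, where $x$ is the restriction of $v(\bs)$ to the first $\tau$ periods of $\bs$, and $x'$ is the restriction of $v(\bs')$ to the last $\tau$ periods of $\bs'$. By periodicity $\|x'\|=\|x\|$. For the same reason, and because $\tau/\delta\le d_1$, the vector $v(\bs)$ has $1/\delta$ disjoint restrictions of norm $\|x\|$. By \eqref{E:lower}, $\|x\|\le2K\delta^{1/r}\Psi$. Hence
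\[
\sld_\delta(F)\le8LK\delta^{1/r}\Psi+1.
\]

On the other hand, if $\bs,\bs'\in\cR_k(\M)$ have the same sizes and disjoint sets of marks, then $\|v(\bs)-v(\bs')\|\ge\Psi$, and so $\|F(\bs)-F(\bs')\|\ge\Psi/(2L)-1$. Theorem \ref{T:4.2} with $\vp=1$ now gives
\[
\frac\Psi{2L}-1\le16LK\delta^{1/r}\Psi+54L\,\delta^{-\theta/2}k^{1/2-\theta/4}+3.
\]
By the choice of $\delta$, it follows that $\Psi\le4L\big(4+54L\,\delta^{-\theta/2}k^{1/2-\theta/4}\big)$. Since $\delta$ depends neither on $k$ nor on $\M$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $X=X_\theta$ with $\theta=1-2/r$. Its linear properties were established in Proposition \ref{P:space}. Suppose that $Z$ coarse Lipschitz embeds into $X$. By Theorem \ref{T:Ribe} it is reflexive, so its normalized basic sequences are weakly null.

Assume that one of them has a spreading model equivalent to the unit vector basis of $\ell_p$. Then Theorem \ref{T:5.1}(i) gives $1/p\ge1/2$, while Theorem \ref{T:5.1}(ii) gives $1/p\le1/2-\theta/4$. This is impossible. In particular, no $\ell_p$ coarse Lipschitz embeds into $X$.

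Assume now that $Z$ contains a symmetric basic sequence $(z_n)$. After passing to its closed span and renorming, we may suppose that $(z_n)$ is a normalized $1$-symmetric basis of $Z$. It is then its own spreading model. The vectors
\[
u_d=\frac1{\varphi(d)}\sum_{d\le n<2d}z_n,\qquad d\in\PP,
\]
form a normalized block sequence. Choose $\M\in[\PP]^\omega$ such that $(u_d)_{d\in\M}$ has a spreading model $(\tilde e_n)$. By symmetry, $\|u_{d_1}+\dots+u_{d_k}\|=\psi(\bd)$ for all $\bd\in[\PP]^k$. Applying Theorem \ref{T:5.1}(ii) to $(z_n)$ and to the tails of $\M$, we obtain $\|\tilde e_1+\dots+\tilde e_k\|\le Ck^{1/2-\theta/4}$ for all $k$. This contradicts Theorem \ref{T:5.1}(i) for $(\tilde e_n)$.
\end{proof}

For Hilbert space the obstruction is of power type.

\begin{cor}\label{C:comp}
For every coarse embedding $f:\ell_2\to X_\theta$ there is $C$ such that
\[
\rho_f(t)\le C\,t^{\frac{2+\theta}{2+2\theta}}\qquad\text{for all }t\ge1.
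\]
\end{cor}

\begin{proof}
Let $(e_n)$ be the unit vector basis of $\ell_2$, let $k\ge2$, and put $F(\bs)=f(v(\bs))$. Then $\er(F)\le\omega_f(1)$ and $\sld_\delta(F)\le\omega_f(\sqrt{2\delta k})\le(\sqrt{2\delta k}+1)\,\omega_f(1)$. For two rulers of order $k$ with disjoint sets of marks, $\|v(\bs)-v(\bs')\|=\sqrt{2k}$. We apply Theorem \ref{T:4.2} with $\delta$ within a factor two of $k^{-\theta/(2+2\theta)}$. This gives $\rho_f(\sqrt{2k})\le C'k^{1/2-\theta/(4+4\theta)}$, with $C'$ independent of $k$. The claim follows because $\rho_f$ is non-decreasing.
\end{proof}

\begin{remark}
The Hamming and Johnson graphs used in \cite{KR,BLS,BLMS} cannot replace the rulers in these arguments. The basis of $X_\theta$ is $1$-subsymmetric. By Krivine's theorem in the form of \cite{Le}, and by \eqref{E:block}, for all $k$ and $\vp>0$ it has an identically distributed block sequence $(x_n)$ any $2k$ terms of which are $(1+\vp)$-equivalent to the unit vector basis of $\ell_2^{2k}$. The maps sending $\{l_1,\dots,l_k\}$ to $\sum_ix_{kl_i+i}$ and to $\sum_ix_{l_i}$ then embed the Hamming graph and the Johnson graph on $[\N]^k$ into $X_\theta$ with distortion $1+\vp$, when these graphs carry their Euclidean metrics, that is, the square roots of the graph metrics. By Dvoretzky's theorem, all finite subsets of $\ell_2$ also embed almost isometrically into $X_\theta$.
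\end{remark}

\begin{remark}
Coarse Lipschitz embeddings cannot be replaced by coarse embeddings in Theorem \ref{thmA}, since $\ell_2$ coarsely embeds into $X_\theta$ by \cite{O}. Nor can ``symmetric'' be replaced by ``subsymmetric'' for these spaces, because $X_\theta$ has a subsymmetric basis. We do not know whether every infinite dimensional super-reflexive space contains a coarse Lipschitz copy of an infinite dimensional space with a subsymmetric basis, or at least with an unconditional basis.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} F.~Baudier and G.~Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

\bibitem{BLMS} F.~Baudier, G.~Lancien, P.~Motakis and Th.~Schlumprecht, \emph{A new coarsely rigid class of Banach spaces}, J. Inst. Math. Jussieu \textbf{20} (2021), 1729--1747; arXiv:1806.00702.

\bibitem{BLS} F.~Baudier, G.~Lancien and Th.~Schlumprecht, \emph{The coarse geometry of Tsirelson's space and applications}, J. Amer. Math. Soc. \textbf{31} (2018), 699--717.

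\bibitem{BeLa} B.~Beauzamy and J.-T.~Laprest\'e, \emph{Mod\`eles \'etal\'es des espaces de Banach}, Hermann, Paris, 1984.

\bibitem{B} B.~M.~Braga, \emph{Asymptotic structure and coarse Lipschitz geometry of Banach spaces}, Studia Math. \textbf{237} (2017), 71--97.

\bibitem{CKKM} P.~G.~Casazza, N.~J.~Kalton, D.~Kutzarova and M.~Masty{\l}o, \emph{Complex interpolation and complementably minimal spaces}, Interaction between functional analysis, harmonic analysis, and probability, Lecture Notes in Pure and Appl. Math. 175, Dekker, New York, 1996, 135--143.

\bibitem{FJ} T.~Figiel and W.~B.~Johnson, \emph{A uniformly convex Banach space which contains no $\ell_p$}, Compositio Math. \textbf{29} (1974), 179--190.

\bibitem{GLZ} G.~Godefroy, G.~Lancien and V.~Zizler, \emph{The non-linear geometry of Banach spaces after Nigel Kalton}, Rocky Mountain J. Math. \textbf{44} (2014), 1529--1583.

\bibitem{JLS} W.~B.~Johnson, J.~Lindenstrauss and G.~Schechtman, \emph{Banach spaces determined by their uniform structures}, Geom. Funct. Anal. \textbf{6} (1996), 430--470.

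\bibitem{K} N.~J.~Kalton, \emph{Uniform homeomorphisms of Banach spaces and asymptotic structure}, Trans. Amer. Math. Soc. \textbf{365} (2013), 1051--1079.

\bibitem{KR} N.~J.~Kalton and N.~L.~Randrianarivony, \emph{The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$}, Math. Ann. \textbf{341} (2008), 223--237.

\bibitem{Kr} J.-L.~Krivine, \emph{Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es}, Ann. of Math. (2) \textbf{104} (1976), 1--29.

\bibitem{KM} J.-L.~Krivine and B.~Maurey, \emph{Espaces de Banach stables}, Israel J. Math. \textbf{39} (1981), 273--295.

\bibitem{KL} D.~Kutzarova and P.-K.~Lin, \emph{Remarks about Schlumprecht space}, Proc. Amer. Math. Soc. \textbf{128} (2000), 2059--2068.

\bibitem{Le} H.~Lemberg, \emph{Nouvelle d\'emonstration d'un th\'eor\`eme de J.-L.~Krivine sur la finie repr\'esentation de $\ell_p$ dans un espace de Banach}, Israel J. Math. \textbf{39} (1981), 341--348.

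\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces II. Function spaces}, Springer, Berlin, 1979.

\bibitem{OS} E.~Odell and Th.~Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, Geometric aspects of functional analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, Basel, 1995, 177--198.

\bibitem{O} M.~I.~Ostrovskii, \emph{Coarse embeddability into Banach spaces}, Topology Proc. \textbf{33} (2009), 163--183.

\bibitem{R78} M.~Ribe, \emph{On uniformly homeomorphic normed spaces II}, Ark. Mat. \textbf{16} (1978), 1--9.

\bibitem{R84} M.~Ribe, \emph{Existence of separable uniformly homeomorphic nonisomorphic Banach spaces}, Israel J. Math. \textbf{48} (1984), 139--147.

\bibitem{S} Th.~Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. \textbf{76} (1991), 81--95.

\bibitem{T} B.~S.~Tsirelson, \emph{Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Funct. Anal. Appl. \textbf{8} (1974), 138--141.

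\end{thebibliography}

\end{document}
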